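\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}

\title[Large homogeneous data for NLS]{On large homogeneous data for the defocusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small
\noindent{\bf Abstract}\\
We construct self-similar solutions of $iu_t+\Delta u=|u|^\al u$ on $\R^d$, $d\ge2$, which start from prescribed homogeneous data of arbitrary size and without symmetry. The angular part of the datum is only square integrable when $\sqrt{1+8/d}-1<\al\le2$, and has finite energy when $\al$ is energy super-critical. This covers the cubic equation in every dimension $d\geq2$ and, for $d\ge4$, all the powers above an exponent smaller than the Strauss exponent. The main tool is a renormalized conformal energy which, up to an integrable error, is monotone in the similarity variable.

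\medskip
\noindent{\bf R\'esum\'e}\\
Nous construisons des solutions auto-similaires de l'\'equation de Schr\"odinger d\'efocalisante issues de donn\'ees homog\`enes de taille arbitraire, sans hypoth\`ese de sym\'etrie. Le r\'esultat couvre l'\'equation cubique en toute dimension $d\geq2$. Il repose sur une formule de monotonie pour une \'energie conforme renormalis\'ee.
}

\section{Introduction}

This paper deals with the initial value problem
\begin{equation}\label{ivp}
\left\{\begin{array}{rcl}
iu_t+\Delta u-|u|^{\al}u&=&0,\qquad x\in\R^d,\quad t>0,\\
u(0,x)&=&u_0(x):=\Omega(x/|x|)\,|x|^{-p},\qquad p=2/\al.
\end{array}\right.
\end{equation}
Here $d\ge2$, $\al>0$, and $\Omega$ is a complex valued function on the unit sphere. The equation and the datum are both unchanged by $u\mapsto\lambda^pu(\lambda^2t,\lambda x)$. One therefore looks for a self-similar solution
\begin{equation}\label{ss}
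u(t,x)=t^{-p/2}\,U(x/\sqrt t),
\end{equation}
whose profile has to solve
\begin{equation}\label{profile}
\Delta U-\frac i2\,(y\cdot\nabla+p)U=|U|^\al U,\qquad y\in\R^d.
\end{equation}
We ask whether such a solution exists when $\Omega$ is large.

We begin with what is known. The datum has infinite mass and infinite energy, and it is not in the critical Sobolev space. Cazenave and Weissler \cite{CW1} obtained self-similar solutions for $\Omega$ regular and small, when $\al_0<\al<4/(d-2)$. The Strauss exponent $\al_0$ is the positive root of $d\al^2+(d-2)\al-4$. Other powers and other classes of data were reached by the same authors \cite{CW2}, by Ribaud and Youssfi \cite{RY}, by Planchon \cite{Pl}, and by Cazenave, Vega and Vilela \cite{CVV}. These works use a contraction in a scale invariant space. They apply to both signs of the nonlinearity and they all need smallness, which cannot be gained here by shortening the time interval.

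Radial profiles solve an ordinary differential equation, see Kavian and Weissler \cite{KW}. Particular large radial profiles, with a logarithmic phase, were recently found in \cite{BCGS} and \cite{OA} in order to produce blow-up. In those constructions the datum is not prescribed. To our knowledge, existence for a given large non-radial $\Omega$ has remained open for every $\al$ and every $d\ge2$.

Set
$$\al_*(d)=\sqrt{1+8/d}-1,\qquad J=x+2it\nabla .$$
One checks that $2/d<\al_*(d)<\al_0$. Our main result is the following.

\begin{theorem}\label{th1}
Let $d\ge2$ and $\al_*(d)<\al\le2$. For every $\Omega\in L^2(\Sp)$ there is a solution $U\in\mathcal C^2(\R^d)$ of \eqref{profile} such that the function \eqref{ss} satisfies, as $t\downarrow0$,
\begin{equation}\label{conv}
u(t)\to u_0\ \text{ in }\mathcal D'(\R^d),\qquad Ju(t)\to xu_0\ \text{ in }L^2_{loc}(\R^d).
\end{equation}
Moreover, for $0<t\le\rho^2$,
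\begin{equation}\label{bound}
\int_{|x|<\rho}\left(|Ju|^2+t^2|u|^{\al+2}\right)dx\le C(d,\al)\left(1+\|\Omega\|_{L^2}^2\right)\rho^{\,d+2-2p}.
\end{equation}
If $\al>4/d$, then also $u(t)\to u_0$ in $L^2_{loc}(\R^d)$.
\end{theorem}

The method comes from the work of Banica and Vega \cite{BV} on the Dirac mass, which has the homogeneity of $u_0$ when $\al=2/d$. For the one dimensional cubic equation they proceed in three steps. The conformal transformation removes the factor $e^{i|x|^2/4t}$ and turns the singular solution into a constant. The energy of the new equation, a form of the pseudo-conformal law of \cite{GV}, is renormalized so as to be finite, and it is then monotone in the defocusing case. Finally the mass is recovered from the energy. We shall follow these three steps, with a different renormalization.

Throughout the paper we write
$$q=d-p,\qquad \nu=\frac d2-p,\qquad\sigma=1+\nu,\qquad m=\al+2 .$$
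The conformal transform of \eqref{ss} is again self-similar. Up to a constant factor its profile is $v=e^{-i|y|^2/4}U$, which solves
\begin{equation}\label{eqv}
\Delta v+\frac i2\,(y\cdot\nabla+q)v=|v|^\al v .
\end{equation}
In our case the background is not constant, and the energy of $v$ in the ball of radius $r$ is expected to grow like $r^{2\sigma}$. Instead of subtracting a background, we divide by this rate and work sphere by sphere. Let $y=r\omega$ and $r=e^s$, denote $\partial_s$ by a prime, and put
\begin{equation}\label{zg}
z=r^{p-2}v,\qquad g=z'+2\sigma z=r^{p-2}(r\partial_r+q)v .
\end{equation}
At a fixed point $x\neq0$, the limit $t\downarrow0$ is the limit $s\to\infty$. Equation \eqref{eqv} becomes
\begin{equation}\label{eqg}
g'+\frac i2r^2g+(\Delta_S+c_0)z=r^{2\al}|z|^\al z,\qquad c_0=q(2-p),
\end{equation}
where $\Delta_S$ is the Laplacian of the sphere. The renormalized energy is
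$$F(s)=\int_{\Sp}\Big(|g|^2-|\nabla_Sz|^2+c_0|z|^2-\frac2m\,r^{2\al}|z|^m\Big)d\omega ,$$
and it obeys
\begin{equation}\label{law}
F'(s)=\int_{\Sp}\Big(4\sigma|\nabla_Sz|^2+\frac{2\gamma}m\,r^{2\al}|z|^m-4\sigma c_0|z|^2\Big)d\omega,
\end{equation}
with
$$\gamma=2\sigma m-2\al=d(\al+2)-\frac8\al .$$
The condition $\al>\al_*(d)$ says that $\gamma>0$. It implies $\sigma>0$ and $q>0$. The last term in \eqref{law} is of lower order. Formally $F(\infty)=\frac14\|\Omega\|^2_{L^2}$, so that \eqref{law} gives an a priori estimate for data of any size. Functionals on spheres and radial multipliers are classical for the linear Helmholtz equation \cite{Ka,PV}.

We shall solve \eqref{eqv} on large balls, where a Keller--Osserman bound \cite{Ke,Os} gives local compactness. The difficulty is to show that the datum is not lost in the limit. For $\al<2$ this follows from \eqref{law} and one integration by parts. The cubic power is exactly the limit of that argument. To treat it we prove that the potential energy cannot concentrate, by using Serre's compensated integrability \cite{Se1,Se2} at several scales.

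For energy super-critical powers the usual energy can take the place of the conformal one.

\begin{theorem}\label{th2}
Let $d\ge3$ and $\al>4/(d-2)$. For every $\Omega\in H^1(\Sp)\cap L^{\al+2}(\Sp)$ there is a solution $U\in\mathcal C^2(\R^d)$ of \eqref{profile} such that the function \eqref{ss} satisfies
$$u(t)\to u_0\quad\text{in }H^1_{loc}(\R^d)\cap L^{\al+2}_{loc}(\R^d)\quad\text{as }t\downarrow0 .$$
\end{theorem}

The monotone quantity used here is the one known for super-critical elliptic equations, see for instance \cite{Pa}. It is not affected by the drift in \eqref{profile}.

There is a parabolic counterpart of these statements. Large self-similar solutions of the Navier--Stokes equations were constructed by Jia and \v Sver\'ak \cite{JS}, and then by Korobkov and Tsai \cite{KT} through an exhaustion by bounded domains, as we do below. In that setting dissipation provides the estimates. Here they come from the sign of the nonlinearity.

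\begin{remark}
In both theorems $u$ is a classical solution for $t>0$, and by elliptic regularity it is $\mathcal C^\infty$ there when $\al$ is an even integer. Theorem \ref{th1} contains the cubic equation for all $d\ge2$, and the quadratic nonlinearity $|u|u$ in $\R^3$. For $d\ge4$ the two theorems together cover every $\al>\al_*(d)$.
\end{remark}

\begin{remark}
We do not treat the powers $\al\le\al_*(d)$, nor $\al>2$ when $d=2$, nor $2<\al\le4$ when $d=3$. We make no claim of uniqueness.
\end{remark}

In \S2 we solve the profile equation on a ball. Theorem \ref{th1} is proved in \S3, except for one estimate in the cubic case, which is the object of \S4. Theorem \ref{th2} is proved in \S5. The non-concentration lemma is left for \S6.

\section{The problem on a ball}

We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and the scalar product of $L^2(\Sp)$, and by $B_L$ the ball $\{|y|<L\}$. The function $N(z)=|z|^\al z$ is $\mathcal C^1$ in the real sense, with $|DN(z)|\le C|z|^\al$. Given a smooth positive function $\chi$ on $\overline{B_L}$, we consider
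\begin{equation}\label{eqchi}
\Delta v+\frac i2\,(y\cdot\nabla+q)v=\chi N(v)\qquad\text{in }B_L .
\end{equation}
In terms of $P=e^{ir^2/8}v$ this reads
\begin{equation}\label{eqP}
\Delta P+\Big(\frac{r^2}{16}+\frac{i\nu}2\Big)P=\chi N(P).
\end{equation}
Multiplying \eqref{eqP} by $\overline P$ and taking the real part, we find
\begin{equation}\label{real}
\frac12\Delta|P|^2=|\nabla P|^2+\chi|P|^m-\frac{r^2}{16}|P|^2 .
\end{equation}
Multiplying \eqref{eqchi} by $\overline v$, taking the imaginary part and integrating over $B_r$, we find the mass law
\begin{equation}\label{mass}
\frac r4\int_{\partial B_r}|v|^2+\frac\nu2\int_{B_r}|v|^2=-\IM\int_{\partial B_r}\overline v\,\partial_rv .
\end{equation}

\begin{lemma}\label{exist}
Equation \eqref{eqchi} has a solution in $\mathcal C^2(\overline{B_L})$ with any prescribed smooth value of $v$ on $\partial B_L$. If $q>0$, it also has one with any prescribed smooth value of $r\partial_rv+qv$ on $\partial B_L$.
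\end{lemma}

\begin{proof}
The two boundary conditions have the form $P=b$ and $r\partial_rP+(q-\frac i4L^2)P=b$, with $b$ smooth. For $Q\in\mathcal C^{1,1/2}(\overline{B_L})$, let $\mathcal TQ=P$ be the solution of
$$-\Delta P=\Big(\frac{r^2}{16}+\frac{i\nu}2\Big)Q-\chi N(Q),$$
with $P=b$ on the boundary in the first case, and $r\partial_rP+qP=\frac i4L^2Q+b$ in the second. By the Schauder theory \cite[Chapter 6]{GT}, $\mathcal T$ takes values in $\mathcal C^{2,1/2}$, and it is a continuous compact map of $\mathcal C^{1,1/2}$ into itself.

Suppose that $P=\lambda\mathcal TP$ with $0<\lambda\le1$, and consider a point where $|P|$ has a positive maximum. Identity \eqref{real} holds with a factor $\lambda$ in its last two terms. So if the point is interior, then $\chi|P|^\al\le L^2/16$ there. If it is on the boundary, then $|P|\le\sup|b|$ in the first case. In the second case
$$0\le\tfrac12\,r\partial_r|P|^2=-q|P|^2+\lambda\RE(b\overline P),$$
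so that $|P|\le\sup|b|/q$. Hence $P$ is bounded independently of $\lambda$. The Schauder estimates then give $\|P\|_{\mathcal C^{2,1/2}}\le C(1+\|P\|_{\mathcal C^{1,1/2}})$, and by interpolation both norms are bounded. The Leray--Schauder theorem \cite[Theorem 11.3]{GT} provides a fixed point.
\end{proof}

\begin{lemma}\label{local}
Let $L\ge2R$, and assume that $\chi+\chi^{-1}+|\nabla\chi|\le M$ on $B_{2R}$. Then every $\mathcal C^2$ solution of \eqref{eqchi} satisfies $\|v\|_{\mathcal C^{2,1/2}(B_R)}\le C(d,\al,R,M)$.
\end{lemma}

\begin{proof}
Let $\zeta=4R^2-r^2$, and take a point of $B_{2R}$ where $\zeta^{4/\al}|P|^2$ has a positive maximum. At this point the gradient of $\log|P|^2+\frac4\al\log\zeta$ vanishes and its Laplacian is nonpositive. This gives $\Delta|P|^2\le C\zeta^{-2}|P|^2$, and \eqref{real} yields $\zeta^2|P|^\al\le C$. The same inequality then holds in all of $B_{2R}$. We conclude by interior elliptic estimates.
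\end{proof}

From now on $\Omega_L=e^{\Delta_S/L}\Omega$. These functions are smooth, $\|\Omega_L\|\le\|\Omega\|$, and they converge to $\Omega$ as $L\to\infty$ in the spaces of Theorems \ref{th1} and \ref{th2}. We write $s_L=\log L$.

\section{The powers up to the cubic one. The conformal energy}

In this section $\al_*(d)<\al\le2$. For $L\ge4$ we choose
$$\chi=\Big(1+\frac{r^2}L\Big)^{-\al/2},\qquad\kappa=\chi\,r^{2\al}.$$
The factor $\chi$ tends to $1$ locally, and will serve to weaken the nonlinearity near $\partial B_L$. For $1\le r\le L$ we have
\begin{equation}\label{kappa}
2^{-\al/2}r^{3\al/2}\le\kappa\le r^{2\al},\qquad 0\le\kappa'/\kappa\le2\al .
\end{equation}
Define $z$ and $g$ by \eqref{zg}, and set
$$W=2i\,e^{ir^2/4}g .$$
By Lemma \ref{exist} there is a solution $v=v_L$ of \eqref{eqchi} such that
\begin{equation}\label{bc}
W(s_L)=\Omega_L .
\end{equation}
Since $r^2\Delta=\partial_s^2+(d-2)\partial_s+\Delta_S$, it satisfies
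\begin{equation}\label{sys}
z'+2\sigma z=g,\qquad g'+\frac i2r^2g+(\Delta_S+c_0)z=\kappa N(z).
\end{equation}
No constant below depends on $L$.

\subsection{A priori estimates}
Let
$$A(s)=\|\nabla_Sz\|^2,\qquad\Pi(s)=\kappa\int_{\Sp}|z|^m,\qquad M_0=1+\|\Omega\|^2 .$$

\begin{prop}\label{apriori}
There is $C=C(d,\al)$ such that, for $0\le s\le s_L$,
\begin{align}
\int_0^{s_L}(A+\Pi)\,ds+\Pi(s_L)&\le CM_0,\label{a1}\\
\|W(s)\|^2&\le\|\Omega\|^2+C\big(A(s)+\Pi(s)+e^{-3s}\big),\label{a2}\\
\|z(s)\|^2&\le Ce^{-3\al s/m}\,\Pi(s)^{2/m}.\label{a3}
\end{align}
\end{prop}

\begin{proof}
Estimate \eqref{a3} follows from H\"older's inequality and \eqref{kappa}. By Young's inequality it implies, for every $\epsilon>0$,
\begin{equation}\label{young}
\|z\|^2\le\epsilon\,\Pi+C_\epsilon e^{-3s}.
\end{equation}

We take the real scalar product of the second equation in \eqref{sys} with $g=z'+2\sigma z$. The term $\frac i2r^2g$ disappears, and we are left with
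$$\frac12\big(\|g\|^2-A+c_0\|z\|^2\big)'-2\sigma A+2\sigma c_0\|z\|^2=\frac1m\Big(\Pi'-\frac{\kappa'}\kappa\Pi\Big)+2\sigma\Pi .$$
Thus $F=\|g\|^2-A+c_0\|z\|^2-\frac2m\Pi$ satisfies
$$F'=4\sigma A-4\sigma c_0\|z\|^2+\frac2m\Big(2\sigma m-\frac{\kappa'}\kappa\Big)\Pi .$$
By \eqref{kappa} the last bracket is at least $\gamma>0$. Using \eqref{young} we get
\begin{equation}\label{mono}
F'\ge4\sigma A+\frac\gamma m\,\Pi-Ce^{-3s}.
\end{equation}

At $s=0$, Lemma \ref{local} gives $|F(0)|\le C$. At $s=s_L$, \eqref{bc} and \eqref{young} give
$$F(s_L)+\frac1m\Pi(s_L)\le\frac14\|\Omega\|^2+CL^{-3}.$$
Integrating \eqref{mono} over $[0,s_L]$ we obtain \eqref{a1}. Integrating it over $[s,s_L]$ we obtain $F(s)\le\frac14\|\Omega\|^2+Ce^{-3s}$. Together with \eqref{young} and $\|W\|=2\|g\|$, this is \eqref{a2}.
\end{proof}

For $S\ge0$ let $I_S=[S,S+1]\cap[0,s_L]$. The proposition shows that
\begin{equation}\label{unit}
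\int_{I_S}\|g\|^2ds\le CM_0,\qquad\int_{I_S}\|z\|^2ds\le CM_0\,e^{-3\al S/m}.
\end{equation}

The effect of the nonlinearity on the datum is measured by
$$\eta(s)=r^{-2}\kappa\,\big\||z|^\al\big\| .$$
Since $2\al\le m$, H\"older's inequality gives
\begin{equation}\label{eta}
\eta\le Cr^{-2}\kappa^{2/m}\,\Pi^{\al/m}=C\chi^{2/m}\,r^{-2(2-\al)/m}\,\Pi^{\al/m}.
\end{equation}

\begin{lemma}\label{decay}
There are $\delta=\delta(d,\al)>0$ and $C=C(d,\al,\|\Omega\|)$ such that, for all $S\ge0$,
$$\int_{I_S}\eta^2\,ds\le Ce^{-\delta S}.$$
\end{lemma}

For $\al<2$ this is immediate from \eqref{eta} and \eqref{a1}, because $2\al/m\le1$. The case $\al=2$ is proved in \S4.

\subsection{Existence of the profile}
By Lemma \ref{local}, a sequence $v_L$ with $L\to\infty$ converges in $\mathcal C^2_{loc}(\R^d)$ to a solution $v$ of \eqref{eqv}. Then $U=e^{ir^2/4}v$ solves \eqref{profile}. The quantities $z,g,W,A,\Pi,\eta$ converge locally uniformly in $s$ to those of $v$, for which $\chi=1$. So the integral bound in \eqref{a1}, the estimates \eqref{a2} and \eqref{unit}, and Lemma \ref{decay} hold for $v$ on $[0,\infty)$. We now show that $v$ has kept the boundary condition.

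\begin{lemma}\label{trace}
The limit $v$ satisfies
$$\lim_{S\to\infty}\int_S^{S+1}\big(\|W-\Omega\|^2+A+\Pi+\|z\|^2\big)\,ds=0 .$$
\end{lemma}

\begin{proof}
We first work with $v_L$. By \eqref{sys},
$$W'=2i\,e^{ir^2/4}\big(\kappa N(z)-(\Delta_S+c_0)z\big).$$
We remove the first term by using the oscillation of $e^{ir^2/4}$. The function
$$\widetilde W=W-4e^{ir^2/4}r^{-2}\kappa N(z)$$
satisfies
$$\widetilde W'=-e^{ir^2/4}\Big(2i(\Delta_S+c_0)z+4\big(r^{-2}\kappa N(z)\big)'\Big).$$
By \eqref{kappa} and \eqref{sys},
$$\big|\big(r^{-2}\kappa N(z)\big)'\big|\le Cr^{-2}\kappa|z|^\al(|g|+|z|).$$
Hence, for $\varphi\in\mathcal C^\infty(\Sp)$,
$$|\langle\widetilde W',\varphi\rangle|\le C_\varphi\big(\|z\|+\eta\|g\|+\eta\|z\|\big),\qquad\|\widetilde W-W\|_{L^1(\Sp)}\le4\eta\|z\| .$$
We apply the Cauchy--Schwarz inequality on each $I_S$, with \eqref{unit} and Lemma \ref{decay}, and we sum. For some $\delta_1>0$ we get
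$$|\langle\widetilde W(s)-\widetilde W(s_L),\varphi\rangle|\le C_\varphi e^{-\delta_1s},\qquad0\le s\le s_L .$$
Since $\Pi(s_L)$ is bounded, \eqref{eta} and \eqref{a3} show that $\eta(s_L)\|z(s_L)\|\to0$ as $L\to\infty$. In view of \eqref{bc}, $\widetilde W(s_L)\to\Omega$ in $L^1(\Sp)$. Therefore the limit $v$ satisfies
$$|\langle\widetilde W(s)-\Omega,\varphi\rangle|\le C_\varphi e^{-\delta_1s},\qquad s\ge0 .$$

From here on we work with $v$. The integral of $\eta\|z\|$ over $[S,S+1]$ tends to zero, so
$$\int_S^{S+1}\langle W,\varphi\rangle\,ds\to\langle\Omega,\varphi\rangle .$$
By \eqref{unit} and density this remains true for $\varphi=\Omega$. On the other hand $A+\Pi$ is integrable on $[0,\infty)$, so \eqref{a2} gives
$$\limsup_{S\to\infty}\int_S^{S+1}\|W\|^2ds\le\|\Omega\|^2 .$$
Expanding the square, we see that the integral of $\|W-\Omega\|^2$ tends to zero. The other three terms are handled by \eqref{a1} and \eqref{unit}.
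\end{proof}

\subsection{Proof of Theorem \ref{th1}}
Let $u$ be given by \eqref{ss}, and let $r=e^s=|x|/\sqrt t$ and $\omega=x/|x|$. Since $J=2it\,e^{i|x|^2/4t}\nabla e^{-i|x|^2/4t}$, we have
\begin{align*}
Ju-xu_0&=|x|^{1-p}\Big((W-\Omega)\,\omega+2i\,e^{ir^2/4}(\nabla_Sz-qz\,\omega)\Big),\\
t\,u&=|x|^{2-p}e^{ir^2/4}z,\qquad t^2|u|^m=|x|^{2-2p}\,r^{2\al}|z|^m .
\end{align*}
Denote by $D(s)$ the integrand in Lemma \ref{trace}. Let $t\le\rho^2$ and $S=\log(\rho/\sqrt t)$. We use the formulas above in the region $\sqrt t<|x|<\rho$, and Lemma \ref{local} in the region $|x|<\sqrt t$. As $d+2-2p=2\sigma$, this gives
\begin{multline*}
\int_{|x|<\rho}\Big(|Ju-xu_0|^2+t^2|u|^m+\rho^{-2}|tu|^2\Big)dx\\
\le CM_0\,t^\sigma+C\rho^{2\sigma}\int_0^Se^{-2\sigma(S-s)}D(s)\,ds .
\end{multline*}
The integrals of $D$ over unit intervals are at most $CM_0$, and $\sigma>0$. This proves \eqref{bound}. By Lemma \ref{trace} the right hand side tends to zero with $t$. Thus $Ju\to xu_0$ and $tu\to0$ in $L^2_{loc}$.

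It follows that $xu=Ju-2i\nabla(tu)\to xu_0$ in $\mathcal D'$. In other words $\int(u(t)-u_0)\varphi\to0$ for every test function such that $\varphi(0)=0$. Here $u_0\in L^1_{loc}$, because $q>0$. Take now a test function $\theta$ with $\theta(0)=1$, and let $\Theta(t)=\int(u(t)-u_0)\theta\,dx$. Testing against $\theta(x)-\theta(2x)$ and using the self-similarity, we get
$$\Theta(t)=2^{-q}\,\Theta(4t)+o(1)\qquad\text{as }t\downarrow0 .$$
Since $\Theta$ is continuous on $(0,\infty)$ and $2^{-q}<1$, it is bounded near zero, and then it tends to zero. This completes the proof of \eqref{conv}.

Assume finally that $\al>4/d$, that is $\nu>0$. In the original variables the mass law \eqref{mass} is
$$\frac\rho2\int_{|x|=\rho}|u|^2+\nu\int_{|x|<\rho}|u|^2=\RE\int_{|x|=\rho}\overline u\;\omega\cdot Ju .$$
We integrate it over $0<\rho<\rho_0$. With the weight $w=|x|/2+\nu(\rho_0-|x|)$, which is bounded above and below on $B_{\rho_0}$, we obtain
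$$\int_{B_{\rho_0}}w|u|^2=\RE\int_{B_{\rho_0}}\overline u\;\omega\cdot Ju .$$
Hence $u(t)$ is bounded in $L^2(B_{\rho_0})$, and it converges weakly to $u_0$ in this space. As $Ju$ converges strongly, the right hand side tends to $\int_{B_{\rho_0}}|x||u_0|^2$. By homogeneity this is equal to $\int_{B_{\rho_0}}w|u_0|^2$. So the weighted norms converge, and the convergence is strong.\qed

\section{The cubic power}

We prove Lemma \ref{decay} for $\al=2$. Now $p=1$, $\nu\ge0$, $\chi=(1+r^2/L)^{-1}$ and $|v|=r|z|$, and \eqref{eta} becomes
$$\eta^2\le C\chi\,\Pi=C\chi^2\int_{\Sp}|v(r\omega)|^4d\omega .$$
The constants in this section may depend on $\|\Omega\|$. Let $R=e^S$, with $R\le L$. If $R\le2$, the estimate follows from \eqref{a1}. If $R\ge L/3$, then $\chi\le C/R$ on $I_S$, and it follows again from \eqref{a1}. So we assume that $2<R<L/3$.

We first recover the mass from the energy. We have $\IM(\overline v\,\partial_rv)=r\IM(\overline zg)$. Since $\nu\ge0$, \eqref{mass} and the Cauchy--Schwarz inequality give $r^2\|z\|\le4\|g\|$, that is
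\begin{equation}\label{masscubic}
\|v(r\,\cdot)\|\le\frac4r\,\|g\| .
\end{equation}

Next we rescale the shell $r\sim R$. Let
$$\mathcal K=\{1\le|x|\le e\},\qquad\mathcal O=\{\tfrac12<|x|<3\},$$
and define on $\mathcal O$
$$h=R^{-2},\qquad\Phi(x)=\chi(R)^{1/2}R^{-1}P(Rx),\qquad k(x)=\frac{\chi(R|x|)}{\chi(R)} .$$
Equation \eqref{eqP} becomes
$$h^2\Delta\Phi+\Big(\frac{|x|^2}{16}+\frac{i\nu h}2\Big)\Phi=k|\Phi|^2\Phi ,$$
where $\frac19\le k\le4$ and $|\nabla k|\le16$. By \eqref{masscubic} and \eqref{unit}, $\int_{\mathcal O}|\Phi|^2\le Ch^2$. Therefore Lemma \ref{tech} below applies, and
$$\int_{I_S}\eta^2ds\le C\chi(R)^2\int_{\mathcal K}|v(Rx)|^4dx=Ch^{-2}\int_{\mathcal K}|\Phi|^4\le Ch^{1/(2d^2)}=Ce^{-S/d^2}.$$
This proves Lemma \ref{decay}.\qed

\section{The energy super-critical powers}

We prove Theorem \ref{th2}. The assumption on $\al$ is $\nu>1$. We take $\chi=1$. By Lemma \ref{exist} there is a solution $U_L$ of \eqref{profile} in $B_L$ with $U_L=L^{-p}\Omega_L$ on the boundary. The function $f=r^pU_L$ satisfies $f(s_L)=\Omega_L$ and
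\begin{equation}\label{eqf}
f''+2(\nu-1)f'+(\Delta_S-c_1)f-\frac i2r^2f'=N(f),\qquad c_1=p(d-2-p)>0 .
\end{equation}

\subsection{A priori estimates}
Let
$$E(\phi)=\|\nabla_S\phi\|^2+c_1\|\phi\|^2+\frac2m\int_{\Sp}|\phi|^m .$$
The real scalar product of \eqref{eqf} with $f'$ gives
$$\big(E(f)-\|f'\|^2\big)'=4(\nu-1)\|f'\|^2 .$$
The quantity in brackets tends to zero as $s\to-\infty$, because $U_L$ is $\mathcal C^1$ at the origin. Hence, for $s\le s_L$,
\begin{gather}
\|f'(s_L)\|^2+4(\nu-1)\int_{-\infty}^{s_L}\|f'\|^2ds=E(\Omega_L),\label{e1}\\
E(f(s))\le E(\Omega_L)+\|f'(s)\|^2.\label{e2}
\end{gather}
Equation \eqref{eqf} can also be written as
$$\big(f+2ir^{-2}f'\big)'=-2ir^{-2}\big(2\nu f'+(\Delta_S-c_1)f-N(f)\big).$$
By \eqref{e2}, the scalar product of the right hand side with a smooth function $\varphi$ is at most $C_\varphi e^{-2s}(1+\|f'\|^2)$. We integrate over $[s,s_L]$ and use \eqref{e1}. This gives, uniformly in $L$,
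\begin{equation}\label{e3}
\big|\big\langle f(s)+2ie^{-2s}f'(s)-\Omega_L,\varphi\big\rangle\big|\le C_\varphi e^{-2s},\qquad0\le s\le s_L .
\end{equation}

\subsection{Proof of Theorem \ref{th2}}
By Lemma \ref{local}, a sequence $U_L$ converges in $\mathcal C^2_{loc}$ to a solution $U$ of \eqref{profile}. The function $f=r^pU$ satisfies $\int_\R\|f'\|^2ds<\infty$, as well as \eqref{e2} and \eqref{e3} with $\Omega$ in place of $\Omega_L$.

Consider the translates $f(S+\cdot)$ on $(0,1)\times\Sp$ as $S\to\infty$. Their $s$-derivatives tend to zero in $L^2$. By \eqref{e2} and \eqref{e3} they converge weakly to $\Omega$ in $H^1\cap L^m$, and
$$\limsup_{S\to\infty}\int_S^{S+1}E(f)\,ds\le E(\Omega).$$
Each of the three terms of $E$ is weakly lower semicontinuous, so each of them converges. By uniform convexity the convergence of the translates is strong. Thus the integrals over $[S,S+1]$ of
$$D(s)=\|f'\|^2+E(f-\Omega)$$
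tend to zero.

We have $u-u_0=|x|^{-p}(f-\Omega)$ and $d-2-2p=d-pm=2(\nu-1)>0$. For $t\le\rho^2$ and $S=\log(\rho/\sqrt t)$, we get as in \S3.3
\begin{multline*}
\int_{|x|<\rho}\Big(|\nabla(u-u_0)|^2+|u-u_0|^m\Big)dx\\
\le Ct^{\nu-1}+C\rho^{2(\nu-1)}\int_0^Se^{-2(\nu-1)(S-s)}D(s)\,ds .
\end{multline*}
The right hand side tends to zero with $t$. Since $m>2$, the theorem follows.\qed

\section{A technical lemma}

We shall use the following theorem of Serre \cite{Se1,Se2}. If $d\ge2$ and $\mathsf S$ is a compactly supported $\mathcal C^1$ field of symmetric positive semi-definite $d\times d$ matrices on $\R^d$, then
\begin{equation}\label{serre}
\int_{\R^d}(\det\mathsf S)^{\frac1{d-1}}\,dx\le C_d\Big(\int_{\R^d}|\dv\mathsf S|\,dx\Big)^{\frac d{d-1}} .
\end{equation}

\begin{lemma}\label{tech}
Let $d\ge2$, and let $\mathcal K$ be a compact subset of a bounded open set $\mathcal O\subset\R^d$. Let $0<h\le1$, and let $\Phi\in\mathcal C^2(\mathcal O)$ solve
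$$h^2\Delta\Phi+(V+ih\beta)\Phi=k|\Phi|^2\Phi ,$$
where $\beta\in\R$, the functions $V$ and $k>0$ are real and $\mathcal C^1$, and
$$|\beta|+|V|+|\nabla V|+k+k^{-1}+|\nabla k|\le M .$$
If $\int_{\mathcal O}|\Phi|^2\le Mh^2$, then
$$\int_{\mathcal K}|\Phi|^4\le C(M,\mathcal K,\mathcal O)\,h^{2+\frac1{2d^2}} .$$
\end{lemma}

\begin{proof}
Let $n=|\Phi|^2$ and $\mathsf e=h^2|\nabla\Phi|^2+n+n^2$. Multiplying the equation by $\overline\Phi$ and taking the real part, we have
\begin{equation}\label{t1}
\frac{h^2}2\Delta n=h^2|\nabla\Phi|^2-Vn+kn^2 .
\end{equation}
For a cube $Q$, denote by $Q^*$ the concentric cube seven times larger. We cover $\mathcal K$ by finitely many dyadic cubes of a fixed side $\ell_0\le1$, such that the union $\mathcal O'$ of the corresponding $Q^*$ is relatively compact in $\mathcal O$. We call them the cubes of generation $0$. Integrating \eqref{t1} against a cut-off function we obtain
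\begin{equation}\label{t2}
\int_{\mathcal O'}\mathsf e\le Ch^2 .
\end{equation}

Let $j_0=2d$, and let $\Lambda$ be the power of two such that $\Lambda\le h^{-1/(j_0+1)}<2\Lambda$. For $j\le j_0$, the cubes of generation $j$ are the dyadic subcubes of side $\ell_j=\ell_0\Lambda^{-j}$ of those of generation $0$. Then $\ell_{j_0}$ is comparable to $h\Lambda$, and so
\begin{equation}\label{t3}
h^2\ell_{j+1}^{-3}=h^2\Lambda\,\ell_{j+1}^{-2}\,\ell_j^{-1}\le C\ell_j^{-1},\qquad j<j_0 .
\end{equation}

We first compare two consecutive generations. Let $Q$ be of generation $j<j_0$, and let $G\subset Q$ be a union of cubes of generation $j+1$. We claim that
\begin{equation}\label{t4}
\int_Gn^2\le C\Big(\frac{|G|}{|Q|}\Big)^{1/d}\int_{Q^*}\mathsf e .
\end{equation}
Consider the symmetric tensor
$$T=h^2\RE\big(\nabla\Phi\otimes\nabla\overline\Phi\big)+\frac14kn^2\,\mathrm{Id},$$
which satisfies $T\ge cn^2\,\mathrm{Id}$ and $|T|\le C\mathsf e$. We multiply the equation by $\nabla\overline\Phi$, take the real part and use \eqref{t1}. In the sense of distributions this gives
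$$\dv T=\frac{h^2}4\nabla\Delta n+\frac n2\nabla V-\frac{n^2}4\nabla k+h\beta\IM\big(\Phi\nabla\overline\Phi\big).$$
The last three terms are bounded by $C\mathsf e$.

Let $\phi\ge0$ be a smooth function of integral one, positive on $[-1,1]^d$ and supported in $(-2,2)^d$. Set $\lambda=\ell_{j+1}$ and $\phi_\lambda=\lambda^{-d}\phi(\cdot/\lambda)$. Let $\zeta\ge0$ be a smooth function equal to $1$ on $Q$, supported in the triple of $Q$, and such that $|\nabla\zeta|\le C/\ell_j$. We apply \eqref{serre} to $\mathsf S=\zeta\,(T*\phi_\lambda)$. Putting the three derivatives of $n$ on $\phi_\lambda$ and using \eqref{t3}, we have
$$\int|\dv\mathsf S|\le C\big(\ell_j^{-1}+h^2\lambda^{-3}+1\big)\int_{Q^*}\mathsf e\le\frac C{\ell_j}\int_{Q^*}\mathsf e .$$
On $Q$ we have $\det\mathsf S\ge(c\,n^2*\phi_\lambda)^d$. Hence
$$\|n^2*\phi_\lambda\|_{L^{d/(d-1)}(Q)}\le\frac C{\ell_j}\int_{Q^*}\mathsf e .$$
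On any cube of side $\lambda$, the function $n^2*\phi_\lambda$ is larger than a constant times the mean of $n^2$ over that cube. So $\int_Gn^2\le C\int_Gn^2*\phi_\lambda$, and \eqref{t4} follows from H\"older's inequality.

Now we say that a cube $Q$ of generation $j$ is light if
$$\int_{Q^*}\mathsf e\le C_0\,h^{2-j/j_0}\,|Q| .$$
By \eqref{t2} we can fix $C_0$ so that all the cubes of generation $0$ are light. If $Q$ is light of generation $j<j_0$, let $G_Q$ be the union of its subcubes of generation $j+1$ which are not light. Their enlargements lie in $Q^*$, and they overlap at most $7^d$ times. Therefore
$$|G_Q|\le7^d\,h^{1/j_0}\,|Q| .$$
We apply \eqref{t4} and sum over the light cubes of the generations $0,\dots,j_0-1$. By \eqref{t2} and the bounded overlap in each generation,
\begin{equation}\label{t5}
\sum_Q\int_{G_Q}n^2\le Ch^{2+\frac1{dj_0}} .
\end{equation}

A point of $\mathcal K$ which belongs to no $G_Q$ lies in a light cube $Q$ of generation $j_0$. By \eqref{t1}, $h^2\Delta n\ge-2Mn$. The local maximum principle \cite[Theorem 9.20]{GT}, applied on balls of radius comparable to $h$, gives
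$$\sup_Qn\le Ch^{-d}\int_{Q^*}n\le Ch^{-d}\,h\,\ell_{j_0}^d\le Ch\Lambda^d\le Ch^{1/2}.$$
So these points contribute at most $Ch^{1/2}\int_{\mathcal O}n\le Ch^{5/2}$ to the integral of $n^2$. Adding \eqref{t5}, where $dj_0=2d^2$, we obtain the lemma.
\end{proof}

\end{document}
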